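# Newton's equation in a rough potential: the threshold for existence is 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how rough a potential can be if Newton's equation is to have a flow. Every bounded potential with more than 3/4 of a derivative in $L^2_{\rm loc}$, and in particular every bounded potential that is Hölder continuous with exponent above 3/4, admits a volume-preserving generalised flow of $C^1$ trajectories, even though the force may be only a distribution. The exponent is sharp in every dimension $d\ge2$: we construct a potential, Hölder continuous of every order below 3/4, that admits no generalised flow. The existence proof cuts each trajectory into steps adapted to the impulse it receives and applies a velocity averaging lemma for rough families of curves.

## 1. Introduction

We study the motion of a classical particle in $\mathbb R^d$,
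$$X''(t)=-\nabla\Phi(X(t)),\qquad X(0)=x,\quad X'(0)=v, \tag{1.1}$$
where the potential $\Phi$ is bounded but has less than one derivative, so that the force need not be a function or a measure.

Since the work of DiPerna & Lions [12], equations with irregular coefficients have been solved for almost every initial value, under the requirement that the solutions do not concentrate volume. For (1.1), a unique flow of this kind exists when the force has bounded variation [1, 5]. Champagnat & Jabin [10] used the oscillation of the force along trajectories to treat $\nabla\Phi\in H^{3/4}\cap L^\infty$. Related cancellations appear in [17] for electromagnetic fields and in [11] for random velocity fields. If only existence is required, a compactness argument works whenever $\nabla\Phi$ is locally integrable.

However, all of these results require the vector field to be a function. Distributional drifts can be treated when an irregular noise is added [3, 9], and when $d=1$ conservation of energy reduces (1.1) to a quadrature. For $d\geq2$, without noise, we know of no existence theorem that covers the potentials in $C^\alpha$ for any $\alpha<1$. Conservation of energy bounds the speed, but nothing obvious prevents the direction of motion from oscillating ever faster as a regularisation is removed.

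In this article we show that such oscillation is excluded when $\alpha>3/4$ and can occur when $\alpha<3/4$. Our exponent refers to the potential, so it lies one full derivative below the hypothesis of [10]. We make no claim of uniqueness.

The rest of this section fixes definitions and notation. Section 2 motivates the exponent, introduces the partitions used in the proof, and states the results. Section 3 constructs the counterexample and Section 4 proves existence. Section 5 lists some remaining questions.

### 1.1. Mathematical preliminaries

For $\Phi\in L^\infty(\mathbb R^d)$, let $\Phi_n$ be its convolution with a standard compactly supported mollifier at scale $2^{-n}$. As in [3], the equation is interpreted through regularisation.

**Definition 1.1.** A curve $X\in C^1([0,\infty);\mathbb R^d)$ is a *solution* if, locally uniformly in $t$,
$$X'(t)=X'(0)-\lim_{n\to\infty}\int_0^t\nabla\Phi_n(X(r))\,dr.$$

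A solution satisfies (1.1) classically while it lies in an open set where $\Phi$ is smooth. The next definition follows Brenier [6] and Ambrosio [1].

**Definition 1.2.** A *generalised flow* is a Borel measure $\eta$ on $C^1([0,\infty);\mathbb R^d)$, concentrated on solutions, whose images $\eta_t$ under $X\mapsto(X(t),X'(t))$ satisfy $\eta_0=dx\,dv$ and $\eta_t\le C_T\,dx\,dv$ for $t\le T<\infty$. It is *volume-preserving* if $\eta_t=dx\,dv$ for all $t$.

Fix an even Schwartz function $\varphi$ with $\hat\varphi=1$ on $\{|\xi|\le1\}$ and $\hat\varphi=0$ on $\{|\xi|\ge2\}$, and put $\varphi_\lambda=\lambda^d\varphi(\lambda\,\cdot)$. In Sections 2 and 4, $\lambda$ and $\mu$ range over $\{1,2,4,\dots\}$. For a function $g(t,x)$ we write $g=\sum_\lambda g_\lambda$, where
$$g_1=\varphi*g,\qquad g_\lambda=(\varphi_\lambda-\varphi_{\lambda/2})*g\quad(\lambda\ge2),$$
and convolutions act in $x$. The norms of $L^2([0,1]\times\mathbb R^d)$ and $L^2(0,1;H^{-s})$ are denoted by $\|\cdot\|$ and $\|\cdot\|_{-s}$. Thus $\|g_\lambda\|\lesssim\lambda^s\|g\|_{-s}$.

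The counterexample uses the Rudin–Shapiro signs.

**Lemma 1.3** ([18]). *There are $\sigma_j\in\{-1,1\}$ such that $\big|\sum_{j=1}^N\sigma_je^{ij\theta}\big|\le5\sqrt N$ for all $N\geq1$ and $\theta\in\mathbb R$.*

## 2. Adaptive partitions of a trajectory

### 2.1. Step length via the impulse of one frequency

The following heuristic is not used in the proofs. A component of the potential with frequency $\lambda$ and amplitude $\lambda^{-\alpha}$ exerts a force of size $\lambda^{1-\alpha}$. Because it oscillates, its impulse along a typical straight line over a time $h$ is only $\lambda^{1-\alpha}(h/\lambda)^{1/2}$.

The line stays within one wavelength of the true trajectory as long as $h$ times this impulse is at most $1/\lambda$. This allows steps of length $h=\lambda^{2\alpha/3-1}$. If successive steps do not cancel, the total impulse in unit time is $\lambda^{1-4\alpha/3}$, which is summable over $\lambda$ exactly when $\alpha>3/4$. At the critical exponent there are $\lambda^{1/2}$ steps.

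When all frequencies are present, the lower ones bend a trajectory by many wavelengths within a single step. We therefore ask only that trajectories move almost linearly relative to each other, and we let the steps depend on the trajectory.

### 2.2. Admissible steps

Let $F\in C_c^\infty([0,1]\times\mathbb R^d;\mathbb R^d)$, and let $(X,V)$ solve
$$X'=V,\qquad V'=F(t,X),\qquad (X,V)(0)=(x,v).$$
This flow preserves Lebesgue measure. For $A\ge1$ set
$$\mathcal B_A=\{|x|\le A,\ |v|\le A\},\qquad T_A=\min\big(1,\inf\{t:|V(t)|\ge2A\}\big).$$
We write $\mathbb E$ for the Lebesgue integral over $(x,v)\in\mathcal B_A$.

For a given trajectory and an interval $I$, define
$$m_\lambda(g;I)=\sup\Big\{\Big|\int_Jg_\lambda(t,X(t)+y)\,dt\Big| : J\subset I\text{ an interval},\ |y|\le1/\lambda\Big\},$$
$$\omega_\mu(I)=m_\mu(F;I)+\mu^{-1}m_\mu(\nabla F;I),\qquad \Gamma_\lambda(I)=|I|\sum_\mu\min(\mu,\lambda)\,\omega_\mu(I).$$
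The quantities $m_\lambda$ and $\omega_\mu$ are monotone and subadditive in $I$. Let $\kappa\in(0,1/8]$ be a constant, to be fixed in Lemma 4.3.

**Definition 2.1.** An interval $I\subset[0,T_A]$ is *$\lambda$-admissible* for the trajectory if $\Gamma_\lambda(I)\le\kappa$. The partition $\mathcal P_\lambda$ of $[0,T_A]$ has nodes
$$t_0=0,\qquad t_{k+1}=\sup\{t\in[t_k,T_A]:\Gamma_\lambda([t_k,t])\le\kappa\},$$
and $n_\lambda$ is its number of steps.

Any subinterval of a $\lambda$-admissible interval is $\mu$-admissible for all $\mu\le\lambda$. Since $F$ is smooth, $\Gamma_\lambda(I)$ is continuous in the endpoints and the initial value, and $\Gamma_\lambda(I)\le C_F|I|^2$. Hence the nodes are measurable, every step except possibly the last has $\Gamma_\lambda(I)=\kappa$, and $n_\lambda$ is bounded by a constant depending only on $F$ and $\kappa$.

### 2.3. Existence of flows

Counting the steps gives an estimate that involves only negative norms. The force may depend on time and need not be a gradient.

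**Theorem 2.2.** *Let $d\ge1$, $0\le s<1/4$ and $A\ge1$. There is $C=C(d,s,A)$ such that, for all smooth compactly supported $F$ and $g$,*
$$\mathbb E\sup_{t\le T_A}\Big|\int_0^tg(r,X(r))\,dr\Big|\le C\,(1+\|F\|_{-s})^{1/3}\,\|g\|_{-s}. \tag{2.1}$$

Taking $g=F$ shows that a force which is small in $L^2H^{-s}$ leaves most trajectories nearly straight. Our main result is the following.

**Theorem 2.3.**

*(a) Let $d\ge1$ and $\Phi\in L^\infty\cap H^\beta_{\rm loc}(\mathbb R^d)$ with $\beta>3/4$. Then (1.1) has a volume-preserving generalised flow. In particular, it has a global solution for almost every initial value. This applies to all bounded $\Phi\in C^\alpha$ with $\alpha>3/4$.*

*(b) Let $d\ge2$. There is a compactly supported $\Phi\in\bigcap_{\alpha<3/4}C^\alpha(\mathbb R^d)$, zero on $\{x_2\le0\}$ and smooth on $\{x_2>0\}$, for which (1.1) has no generalised flow.*

The proof of (a) uses the restriction on $\beta$ only through (2.1). By (b), estimate (2.1) therefore fails for every $s>1/4$ when $d\ge2$.

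**Remark 2.4.** By duality, (2.1) is a velocity averaging estimate. The basic lemma for free transport is due to Golse, Lions, Perthame & Sentis [14]. DiPerna & Lions [13] obtain a quarter of a derivative by treating the force term as a source, which for bounded densities requires $F\in L^2$. Versions along the flows of smooth or Lipschitz forces appear in [4, 15].

Our Lemma 4.1 applies the Fourier argument of [14] at successive scales, in a manner resembling the butterfly algorithm [7]. Partitions of the type in Definition 2.1 are familiar from rough path theory [8]. Lemma 4.2 uses the field averaged along a curve, as in [9].

## 3. An example below the threshold

The construction is modelled on the steering of particles by bent crystals, proposed by Tsyganov [19]. A weak periodic potential with curved valleys traps the particles that travel almost parallel to them and turns these particles through a fixed angle. We superpose such potentials for many directions, using Lemma 1.3 to keep the sum small.

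Let $\Psi$ be a smooth potential on $\mathbb R^2$ supported in $\{b<x_2<b'\}$, and let $e_2=(0,1)$. Call a point
$$(x_1,v)\in[-1,1]\times\{|v-e_2|\le1/2\}$$
*undeflected* if the trajectory that leaves $(x_1,b)$ with velocity $v$ reaches $\{x_2=b'\}$ and satisfies $|V-v|\le c_0$ until then.

**Proposition 3.1.** *There is an absolute constant $c_0\in(0,1/10]$ with the following property. For any $0<\alpha<3/4$, $\delta>0$ and $0<b<b'\le1$, there is $\Psi\in C_c^\infty((-4,4)\times(b,b'))$ such that $\|\Psi\|_{C^\alpha}\le\delta$ and the undeflected points have Lebesgue measure at most $\delta$.*

*Proof.* Choose $\varepsilon\in(0,1/2]$ with $\alpha(2+3\varepsilon)<3/2$. Let $c\in(0,1/10]$ be an absolute constant, fixed in Step 3. For a parameter $w\to0$, put
$$\Omega=w^{-\varepsilon},\qquad\lambda=\Omega^3w^{-2},\qquad\Delta=\Omega w,\qquad a=\Omega^2,\qquad M=\lceil1/\Delta\rceil.$$

*Step 1: the potential.* Place disjoint horizontal layers of thickness $c/a+2/\lambda$ in the strip $b<x_2<b'$. For small $w$ there is room for at least $(b'-b)\Omega^2$ of them. In each layer let $y\in[-1/\lambda,\,c/a+1/\lambda]$ be the appropriate translate of $x_2$, and set
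$$\Psi=w^2\chi_0(x_1)\chi(y)\sum_{|j|\le M}\sigma_j\cos\Big(\lambda\big(x_1-(j+\rho)\Delta y-\tfrac12ay^2\big)+\vartheta\Big).$$
The signs are those of Lemma 1.3, reindexed. The fixed cutoff $\chi_0\in C_c^\infty(-4,4)$ equals one on $[-3,3]$. The cutoff $\chi$ equals one on $[0,c/a]$, vanishes near the edges of the layer, and satisfies $|\chi'|\lesssim\lambda$. The parameters $\rho\in[0,1)$ and $\vartheta\in[0,2\pi)$ are uniformly distributed and independent, with new copies for each layer.

Lemma 1.3 and summation by parts give $|\Psi|\lesssim w^2\sqrt M\lesssim w^{3/2}$ and $|\nabla\Psi|\lesssim\lambda w^{3/2}$. Hence, for every realisation,
$$\|\Psi\|_{C^\alpha}\lesssim w^{3/2}\lambda^\alpha\to0.$$

*Step 2: motion near one valley.* Consider a trajectory of energy $\nu^2/2$, where $\nu\in[1/2,3/2]$, in the region where both cutoffs equal one. While $V_2>0$ we may use $y$ as time. The pair $(x_1,p)=(X_1,V_1)$ then has Hamiltonian $-\sqrt{\nu^2-2\Psi-p^2}$.

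Fix $j$. The valleys of the $j$th term have slope $q=(j+\rho)\Delta+ay$. Put
$$u(q)=\frac{\nu}{\sqrt{1+q^2}},\qquad p_*(q)=q\,u(q),\qquad P=\frac{p-p_*(q)}{w},\qquad\tau=\lambda wy,\qquad\theta=\Omega\tau.$$
Let $Y$ be the argument of the $j$th cosine, shifted by $\pi$ if $\sigma_j=1$. We may also shift $Y$ by any multiple of $2\pi$. Then
$$\Psi=w^2\big(G(Y,\theta)-\cos Y\big),\qquad G=-\sigma_j\sum_{i\ne j}\sigma_i\cos\big(Y-(i-j)\theta\big).$$
We have $dq/d\tau=w/\Omega$. In the time $\tau$, the pair $(Y,P)$ has Hamiltonian
$$H=w^{-2}\Big(u-\sqrt{u^2-2p_*wP-w^2P^2-2\Psi}-qwP\Big)+\frac{p_*'(q)}{\Omega}\,Y+\frac1u.$$
The last term does not affect the motion.

In this step and the next, $O(\cdot)$ and $o(\cdot)$ bounds on functions hold in every fixed $C^N$ norm in $(Y,P,q)$, for $|Y|,|P|\le3$ and $|q|\le1$. They are uniform in $\theta$, $\nu$ and $j$. Since $\Psi=O(w^{3/2})$ and $w^{1/2}\le1/\Omega$, Taylor expansion gives
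$$H=H_0+\frac Gu+O(\Omega^{-1}),\qquad H_0=\frac{\nu^2P^2}{2u^3}+\frac{1-\cos Y}{u}.$$

*Step 3: trapping.* We remove the fast angle $\theta$ by classical averaging [2, Chapter 6]. A generating function $Y\tilde P-S(Y,\tilde P,q,\theta)$ replaces $H$ by
$$H-\Omega\,\partial_\theta S-(w/\Omega)\,\partial_qS.$$

First take $S=(\Omega u)^{-1}\int_0^\theta G$. It is periodic in $\theta$, and termwise integration shows that it is $O(\Omega^{-1}\log M)$. Since $S$ does not depend on $\tilde P$, the variable $Y$ is unchanged and $G/u$ cancels exactly. The new Hamiltonian is $H_0+O(\Omega^{-1/2})$.

Next suppose that $H=\bar H+\mathcal R$, where $\bar H=O(1)$ is independent of $\theta$, and $\mathcal R=O(\epsilon_0)$ has mean zero in $\theta$, with $\epsilon_0\le1$. The choice $S=\Omega^{-1}\int_0^\theta\mathcal R$ produces the Hamiltonian $\bar H+O(\epsilon_0/\Omega)$, again periodic in $\theta$. Repeat this a number of times depending only on $\varepsilon$, shrinking the domain by $o(1)$ each time. We obtain coordinates within $o(1)$ of $(Y,P)$ in which
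$$H=\bar H+O(w^2),\qquad\bar H=H_0+o(1),\qquad\partial_\theta\bar H=0.$$

While $|Y|,|P|\le2$, it follows that $|d\bar H/d\tau|\le C_1w/\Omega+O(w^2)$, with $C_1$ absolute. The passage from $y=0$ to $y=c/a$ takes $\tau$-time $c\Omega/w$, so $\bar H$ changes by at most $C_1c+o(1)$.

On this domain $H_0$ is comparable to $Y^2+P^2$, with absolute constants. We may therefore fix $c$ so that, for small $w$, any trajectory with $|Y|,|P|\le2c$ and $|q|\le4/5$ at $y=0$ keeps $|Y|,|P|\le1$ up to $y=c/a$. Along it $V_2$ stays close to $u>0$, which justifies the use of $y$ as time. Since $p_*'\ge2^{-5/2}$ on $[-1,1]$, its velocity component $V_1$ increases by at least
$$2^{-5/2}c-O(w)\ge c/6. \tag{3.1}$$

*Step 4: many layers.* Put $c_0=c/20$ and fix $(x_1,v)$. Suppose that the trajectory reaches a given layer with $|V-v|\le c_0$ so far. It enters with speed $\nu=|v|$, with $|X_1|\le2$, and with slope $q_0=V_1/V_2$ satisfying $|q_0|\le3/4$. This event and the entry state depend only on the earlier layers.

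With probability $2c/\Omega$, some $j$ satisfies $|(j+\rho)\Delta-q_0|\le cw$. Given this, with probability $c/\pi$ the straight continuation of the trajectory has $Y$ within $c$ of $2\pi\mathbb Z$ at $y=0$. Crossing $-1/\lambda\le y\le0$ changes the velocity by only $O(w^{3/2})$. The true trajectory then has $|Y|,|P|\le2c$ at $y=0$, and (3.1) shows that it is deflected.

The probability that $(x_1,v)$ is undeflected is therefore at most
$$\Big(1-\frac{2c^2}{\pi\Omega}\Big)^{(b'-b)\Omega^2},$$
which tends to zero. Fubini's theorem provides the required realisation. ∎

*Proof of Theorem 2.3(b).* Let $b_n=4^{-n}$ for $n\geq1$, and let $\alpha_n\uparrow3/4$. Take $\Psi_n$ from Proposition 3.1 for the interval $(2b_n,4b_n)$, with exponent $\alpha_n$ and $\delta=2^{-n}$. Set $\Phi=\sum_n\Psi_n$. If $d>2$, multiply by a smooth cutoff in $(x_3,\dots,x_d)$ that equals one on the ball of radius 2. Then $\Phi$ has the stated regularity and vanishes on each strip $b_n\le x_2\le2b_n$.

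Let $E_n$ consist of the phase points in this strip whose straight continuation meets $\{x_2=2b_n\}$ at an undeflected point for $\Psi_n$. If $d>2$, require also that the remaining position and velocity components lie in the unit ball. Then $|E_n|\lesssim2^{-n}b_n$.

Suppose that $\eta$ is a generalised flow. Let $U_n$ be the set of curves for which $(X,X')$ spends time at least $b_n/2$ in $E_n$ during $[0,2]$. Then
$$\eta(U_n)\le\frac2{b_n}\int_0^2\eta_t(E_n)\,dt\lesssim2^{-n}.$$

A solution starting in $D=\{|x+e_2|\le1/4,\ |v-e_2|\le1/4\}$ travels straight to $\{x_2=0\}$. It arrives by time $5/3$, within distance $2/3$ of the origin. Its velocity is continuous, so for all large $n$ it crosses $b_n\le x_2\le4b_n$ inside the unit ball, before time 2, with $|X'-v|\le c_0/2$. It is a classical solution there, and hence belongs to $U_n$.

Fatou's lemma now gives $|D|\le\liminf_n\eta(U_n)=0$, a contradiction. ∎

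This argument does not depend on how the equation is interpreted on $\{x_2=0\}$, provided that velocities are continuous.

## 4. Proof of the existence result

The first lemma concerns only curves. Fix a real even Schwartz function $\psi$ such that $\hat\psi$ equals one on $\{1/2\le|\xi|\le2\}$ and is supported in $\{1/4\le|\xi|\le4\}$.

**Lemma 4.1.** *For every $\varepsilon>0$ there are $\kappa_0,C>0$, depending only on $d$ and $\varepsilon$, with the following property. Let $R\ge1$, let $\Lambda\subset\mathbb Z^d\times\mathbb Z^d$ be finite, and let $\gamma_a\in C^1([0,1];\mathbb R^d)$, $a\in\Lambda$, satisfy*
$$|(\gamma_a(0),\gamma_a'(0))-a|\le3\sqrt d,\qquad|\gamma_a'(t)|\le R,$$
$$|(\gamma_a-\gamma_b)'(t)-(\gamma_a-\gamma_b)'(0)|\le\kappa_0|a-b|$$
*for all $a,b,t$. Then every $g\in L^2$ with spatial Fourier support in $\{1/2\le|\xi|\le2\}$ satisfies*
$$\sum_{a\in\Lambda}\Big|\int_0^1g(t,\gamma_a(t))\,dt\Big|^2\le CR^{d-1+\varepsilon}\|g\|^2.$$

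*Proof.* Since $g=\psi*g$, by duality it suffices to prove
$$\Big\|\sum_ac_a\psi(x-\gamma_a(t))\Big\|^2\le CR^{d-1+\varepsilon}\sum_a|c_a|^2. \tag{4.1}$$
Let $K\ge2$ be an integer and put $\kappa_0=1/K$. Until $K$ is chosen in Step 3, implicit constants depend only on $d$. Writing $a=(a_1,a_2)$, the hypotheses give
$$\begin{aligned}|\gamma_a(t)-\gamma_b(t)-(a_1-b_1)-t(a_2-b_2)|&\le\kappa_0|a-b|+O(1),\\ |\gamma_a'(t)-\gamma_b'(t)-(a_2-b_2)|&\le\kappa_0|a-b|+O(1).\end{aligned} \tag{4.2}$$

For $L\in\{1,K,K^2,\dots\}$, a *cell of side $L$* is a nonempty set
$$B=\Lambda\cap L\big((i,j)+[0,1)^{2d}\big),\qquad i,j\in\mathbb Z^d.$$
We call $j$ its velocity index. Choose $a_B\in B$, write $\gamma_B=\gamma_{a_B}$, and set
$$u_B=\sum_{a\in B}c_a\psi(x-\gamma_a(t)),$$
$$N(B)^2=\|u_B\|^2+L^{-2}\|(\partial_t+\gamma_B'\cdot\nabla)u_B\|^2+\sum_{a\in B}|c_a|^2.$$
A cell of side one is a single point $a$, and then $N(B)\lesssim|c_a|$.

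*Step 1: cells with the same velocity index.* Suppose that for cells of side $L$ with a common velocity index we are given functions satisfying
$$\|h_B\|\lesssim N(B),\qquad|h_B|\lesssim\sum_{a\in B}|c_a|(1+|x-\gamma_a|)^{-3d}.$$
We claim that
$$\Big\|\sum_Bh_B\Big\|^2\lesssim\sum_BN(B)^2. \tag{4.3}$$

By (4.2), two such cells satisfy $|\gamma_B-\gamma_{B'}|\ge L|i-i'|/2-O(L)$. The weights $W_B=(1+|x-\gamma_B|/L)^d$ therefore satisfy $\sum_BW_B^{-2}\lesssim1$. By Cauchy–Schwarz, it is enough to show that $\|W_Bh_B\|\lesssim N(B)$.

This is clear on the region $|x-\gamma_B|\le C_dL$. If $C_d$ is large, then outside this region $|x-\gamma_a|\ge|x-\gamma_B|/2\ge L$ for all $a\in B$. There
$$W_B|h_B|\lesssim L^{-d}\sum_{a\in B}|c_a|(1+|x-\gamma_a|)^{-d}.$$
Since $\#B\le L^{2d}$, the right side has norm $\lesssim(\sum_{a\in B}|c_a|^2)^{1/2}$. This proves (4.3).

*Step 2: from one scale to the next.* Let $Q$ be a cell of side $KL$. We show that
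$$N(Q)^2\le C_*K^{d-1}\sum_{B\subset Q}N(B)^2, \tag{4.4}$$
where $B$ runs over cells of side $L$ and $C_*$ depends only on $d$.

The velocity indices of these cells lie in a cube of $K^d$ lattice points. Put $v_j=Lj-(a_Q)_2$, so that $|v_j|\lesssim KL$. Since $\kappa_0K=1$, (4.2) gives
$$|\gamma_a'-\gamma_Q'-v_j|\lesssim L$$
whenever $a\in B\subset Q$ and $B$ has velocity index $j$.

Let $D_j=\partial_t+(\gamma_Q'+v_j)\cdot\nabla$. Because $\|\nabla u_B\|\le4\|u_B\|$, both $u_B$ and $L^{-1}D_ju_B$ satisfy the hypotheses of Step 1. If $U_j$ is the sum of the $u_B$ with $B\subset Q$ of velocity index $j$, then
$$\sum_j\big(\|U_j\|^2+L^{-2}\|D_jU_j\|^2\big)\lesssim\sum_{B\subset Q}N(B)^2. \tag{4.5}$$

Take the Fourier transform in $x$ and fix $\xi$ with $1/4\le|\xi|\le4$. Define
$$H_j(t)=e^{i\xi\cdot(\gamma_Q(t)+tv_j)}\hat U_j(t,\xi),\qquad G(t)=\sum_je^{-itv_j\cdot\xi}H_j(t).$$
On $[0,1]$, the functions $H_j'$, $G$ and $G'$ have the same moduli as the spatial Fourier transforms of $D_jU_j$, $u_Q$ and $(\partial_t+\gamma_Q'\cdot\nabla)u_Q$, respectively.

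Extend each $H_j$ to $\mathbb R$ by reflection and a fixed cutoff. Since $L\ge1$, this increases $\int(|H_j|^2+L^{-2}|H_j'|^2)$ by at most a constant factor. The Fourier transform in time of the resulting $G$ is $\sum_j\hat H_j(\tau+v_j\cdot\xi)$. Moreover,
$$\sum_j\frac{1+\tau^2/(KL)^2}{1+(\tau+v_j\cdot\xi)^2/L^2}\lesssim\sum_j\Big(\frac1{K^2}+\frac1{1+(\tau+v_j\cdot\xi)^2/L^2}\Big)\lesssim K^{d-1}.$$
For the last bound, sum first over a coordinate $j_k$ for which $|\xi_k|\ge1/(4\sqrt d)$. Cauchy–Schwarz and Plancherel's theorem now give
$$\int_0^1\big(|G|^2+(KL)^{-2}|G'|^2\big)\lesssim K^{d-1}\sum_j\int_0^1\big(|H_j|^2+L^{-2}|H_j'|^2\big).$$
Integrating in $\xi$ and using (4.5) proves (4.4).

*Step 3: iteration.* Choose $K$ with $K^\varepsilon\ge C_*$, and let $L$ be the first power of $K$ with $L\ge R$. By (4.4), the cells of side $L$ satisfy
$$\sum_BN(B)^2\lesssim L^{d-1+\varepsilon}\sum_a|c_a|^2.$$
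They have only $O(1)$ different velocity indices, and $L\le KR$. Thus (4.3) gives (4.1). ∎

We return to the setting of Section 2.2. Admissibility provides the relative linearity required in Lemma 4.1.

**Lemma 4.2.** *Let $I=[t_0,t_0+h]$ be $\lambda$-admissible for two trajectories $X$ and $\tilde X$. Then $z(t)=\lambda(\tilde X-X)(t_0+ht)$ satisfies*
$$\sup_{0\le t\le1}|z'(t)-z'(0)|\le8\kappa\big(1+|z(0)|+|z'(0)|\big).$$

*Proof.* Put $\delta=\tilde X-X$ and $D=\sup_I|\delta|+h\sup_I|\delta'|$. Let $\omega_\mu$ and $\tilde\omega_\mu$ be the values of $\omega_\mu(I)$ for the two trajectories. We claim that, for $t\in I$,
$$\Big|\int_{t_0}^t\big(F_\mu(r,\tilde X)-F_\mu(r,X)\big)\,dr\Big|\le\min(1,\mu D)(\omega_\mu+\tilde\omega_\mu).$$

This is immediate if $\mu D>1$. Otherwise set $\mathcal A(t,y)=\int_{t_0}^tF_\mu(r,X(r)+y)\,dr$. By the chain rule, the integral equals
$$\mathcal A(t,\delta(t))-\mathcal A(t,0)-\int_{t_0}^t\nabla_y\mathcal A(r,\delta(r))\,\delta'(r)\,dr.$$
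The claim follows because $|\nabla_y\mathcal A|\le\mu\omega_\mu$ for $|y|\le1/\mu$.

Now $\min(1,\mu D)\le\min(\mu,\lambda)(D+1/\lambda)$. Summing over $\mu$ gives
$$h|\delta'(t)-\delta'(t_0)|\le2\kappa(D+1/\lambda).$$
If $S$ denotes the supremum in the statement, this implies
$$S\le2\kappa(1+\lambda D)\le2\kappa\big(1+|z(0)|+2|z'(0)|+2S\big).$$
Since $\kappa\le1/8$, the last term can be absorbed. ∎

From now on $\varepsilon=(1/4-s)/2$, and implicit constants may depend on $d$, $s$ and $A$.

**Lemma 4.3.** *The constant $\kappa=\kappa(d,s)$ can be chosen so that the following holds. Assign measurably to each trajectory a finite family $\mathcal I$ of non-overlapping $\lambda$-admissible intervals. Then*
$$\mathbb E\sum_{I\in\mathcal I}m_\lambda(g;I)^2\lesssim\lambda^{-1+2\varepsilon}\|g_\lambda\|^2\lesssim\lambda^{-1/2-2\varepsilon}\|g\|_{-s}^2.$$

*Proof.* The second inequality follows from the choice of $\varepsilon$. For the first, let
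$$g^*(t,x)=\sup_{|y|\le1/\lambda}|g_\lambda(t,x+y)|.$$
The identity $g_\lambda=\varphi_{2\lambda}*g_\lambda$ and Young's inequality give $\|g^*\|\lesssim\|g_\lambda\|$. Since the flow preserves volume and $|V|\le2A$ up to time $T_A$,
$$\mathbb E\int_0^{T_A}g^*(t,X(t))^2\,dt\lesssim\|g_\lambda\|^2. \tag{4.6}$$
With Cauchy–Schwarz, this settles the case $\lambda=1$.

Let $\lambda\ge2$, and fix a dyadic interval $J=[t_0,t_0+h]\subset[0,1]$ with $h\ge1/\lambda$. Define
$$Z_J=\mathbf 1_{\{J\text{ is }\lambda\text{-admissible}\}}\sup_{|y|\le1/\lambda}\Big|\int_Jg_\lambda(t,X(t)+y)\,dt\Big|^2.$$
Sort the trajectories for which $J$ is admissible according to the cube $a+[0,1)^{2d}$, $a\in\mathbb Z^{2d}$, that contains $(\lambda X(t_0),\lambda hV(t_0))$. There are finitely many classes, each of measure at most $\lambda^{-2d}h^{-d}$.

From each class choose any trajectory $X_a$ and any $y_a$ with $|y_a|\le1/\lambda$, and put
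$$\gamma_a(t)=\lambda\big(X_a(t_0+ht)+y_a\big).$$
By Lemma 4.2, these curves satisfy the hypotheses of Lemma 4.1 with $R=2A\lambda h$, provided that $\kappa$ is a sufficiently small multiple of $\kappa_0$. We fix such a $\kappa$.

Apply Lemma 4.1 to $g_\lambda(t_0+ht,x/\lambda)$ and take the supremum over the choices. This gives
$$\begin{aligned}\mathbb EZ_J&\lesssim\lambda^{-2d}h^{-d}\cdot h^2(\lambda h)^{d-1+\varepsilon}\cdot\lambda^dh^{-1}\|g_\lambda\|^2_{L^2(J\times\mathbb R^d)}\\&\le\lambda^{-1+\varepsilon}\|g_\lambda\|^2_{L^2(J\times\mathbb R^d)}.\end{aligned} \tag{4.7}$$

We finish with the Rademacher–Menshov argument. Any subinterval of $I\in\mathcal I$ splits into at most two dyadic intervals of each length $1,\frac12,\dots,\frac1\lambda$, together with at most two pieces of length at most $1/\lambda$. The dyadic intervals are admissible, and each lies in only one member of $\mathcal I$. Hence
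$$\sum_{I\in\mathcal I}m_\lambda(g;I)^2\lesssim\log\lambda\sum_{|J|\ge1/\lambda}Z_J+\frac1\lambda\int_0^{T_A}g^*(t,X(t))^2\,dt.$$
The result follows from (4.6), (4.7) and $\log^2\lambda\lesssim\lambda^\varepsilon$. ∎

**Lemma 4.4.** *For every $\lambda$, we have $\mathbb En_\lambda\lesssim(1+\|F\|_{-s})^{2/3}\lambda^{1/2}$.*

*Proof.* Put $\Theta=\|F\|_{-s}$ and $Z=\sup_\lambda\lambda^{-1/2}\,\mathbb En_\lambda$. By the remarks after Definition 2.1, $Z$ is finite.

At least $n_\lambda-1$ steps satisfy $\Gamma_\lambda(I)=\kappa$, and their lengths sum to at most one. Cauchy–Schwarz gives
$$\sqrt\kappa\,(n_\lambda-1)\le\Big(\sum_\mu\min(\mu,\lambda)\sum_{I\in\mathcal P_\lambda}\omega_\mu(I)\Big)^{1/2}. \tag{4.8}$$

If $\mu\le\lambda$, the steps of $\mathcal P_\lambda$ are $\mu$-admissible. If $\mu>\lambda$, subadditivity lets us pass to the common refinement of $\mathcal P_\lambda$ and $\mathcal P_\mu$. It has at most $n_\lambda+n_\mu$ steps, all $\mu$-admissible.

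In either case apply Cauchy–Schwarz and then Lemma 4.3 to $F$ and $\mu^{-1}\nabla F$, noting that $\mu^{-1}\|\nabla F_\mu\|\lesssim\|F_\mu\|$. We obtain
$$\mathbb E\sum_{I\in\mathcal P_\lambda}\omega_\mu(I)\lesssim Z^{1/2}\max(\mu,\lambda)^{1/4}\mu^{-1/4-\varepsilon}\,\Theta.$$
Also,
$$\sum_\mu\min(\mu,\lambda)\max(\mu,\lambda)^{1/4}\mu^{-1/4-\varepsilon}\lesssim\lambda.$$
Integrating (4.8) over $\mathcal B_A$ therefore gives
$$\mathbb En_\lambda\lesssim1+\lambda^{1/2}\Theta^{1/2}Z^{1/4}.$$
Thus $Z\lesssim1+\Theta^{1/2}Z^{1/4}$. Since $Z$ is finite, $Z\lesssim1+\Theta^{2/3}$. ∎

*Proof of Theorem 2.2.* For each trajectory,
$$\sup_{t\le T_A}\Big|\int_0^tg(r,X(r))\,dr\Big|\le\sum_\lambda\sum_{I\in\mathcal P_\lambda}m_\lambda(g;I).$$
By Cauchy–Schwarz and Lemmas 4.3 and 4.4, the integral of the right side over $\mathcal B_A$ is bounded by a constant times
$$\sum_\lambda(\mathbb En_\lambda)^{1/2}\lambda^{-1/4-\varepsilon}\|g\|_{-s}\lesssim(1+\|F\|_{-s})^{1/3}\|g\|_{-s}\sum_\lambda\lambda^{-\varepsilon}.$$
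The last sum is finite. ∎

*Proof of Theorem 2.3(a).* We may assume that $\beta\le1$. Fix $s\in(1-\beta,1/4)$. Each $\Phi_n$ generates a global volume-preserving flow, and conservation of energy gives
$$\big||V(t)|^2-|v|^2\big|\le4\|\Phi\|_\infty. \tag{4.9}$$
Partition $\mathbb R^{2d}$ into unit cubes $Q$. Let $\eta^{n,Q}$ be the image of Lebesgue measure on $Q$ under the map that sends an initial value to its trajectory for $\Phi_n$.

Fix $Q$ and an integer $T$. By (4.9), there is an $A$, independent of $n$, such that these trajectories remain in $\mathcal B_A$ up to time $T$. Choose $\chi\in C_c^\infty(\mathbb R^d)$ equal to one near $\{|x|\le A\}$. Then
$$\|\chi\nabla(\Phi_n-\Phi)\|_{H^{-s}}\le C\,2^{-n(\beta+s-1)}. \tag{4.10}$$
In particular, the forces $F=-\chi\nabla\Phi_n$ are bounded in $H^{-s}$.

For a smooth potential $\Psi$, define
$$\mathcal E_\Psi(X)=\sup_{t\le T}\Big|X'(t)-X'(0)+\int_0^t\nabla\Psi(X(r))\,dr\Big|.$$
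Apply Theorem 2.2 with $g=\chi\nabla(\Psi-\Phi_n)$ on each interval $[k,k+1]\subset[0,T]$. This is legitimate because the states at time $k$ are distributed according to Lebesgue measure on a subset of $\mathcal B_A$. We find
$$\int\mathcal E_\Psi\,d\eta^{n,Q}\le C\|\chi\nabla(\Psi-\Phi_n)\|_{H^{-s}}, \tag{4.11}$$
with $C$ independent of $n$ and $\Psi$.

The modulus of continuity of $X'$ on $[0,T]$ at scale $\delta$ is at most
$$2\mathcal E_\Psi(X)+\delta\sup_{|x|\le A}|\nabla\Psi|.$$
Take $\Psi=\Phi_m$, and let $n\to\infty$, then $\delta\to0$, then $m\to\infty$. By (4.10) and (4.11), the mean of this modulus tends to zero. Since $T$ is arbitrary, the sequence $(\eta^{n,Q})_n$ is tight in $C^1([0,\infty);\mathbb R^d)$. Along a diagonal subsequence it converges weakly, for every $Q$, to a probability measure $\eta^Q$. Put $\eta=\sum_Q\eta^Q$.

By (4.9), only finitely many cubes, independently of $n$, contain initial values that reach a given compact set at time $t$. Preservation of volume therefore passes to the limit, so $\eta_t=dx\,dv$.

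The functional $\mathcal E_\Psi$ is continuous and nonnegative, so (4.11) gives
$$\int\mathcal E_\Psi\,d\eta^Q\le C\|\chi\nabla(\Psi-\Phi)\|_{H^{-s}}. \tag{4.12}$$
With (4.10), this implies $\sum_m\mathcal E_{\Phi_m}(X)<\infty$ for $\eta^Q$-almost every $X$. This holds for all $Q$ and $T$, so $\eta$ is concentrated on solutions. ∎

Estimate (4.12) also shows that the interpretation of the force along $\eta$ does not depend on the mollifier. For any smooth $\Psi_m\to\Phi$ in $H^\beta_{\rm loc}$, the integrals $-\int_0^t\nabla\Psi_m(X)\,dr$ converge to $X'(t)-X'(0)$ in $L^1(\eta^Q)$, locally uniformly in time.

## 5. Conclusions and future work

In every dimension $d\geq2$, the critical regularity of the potential for existence of a generalised flow is 3/4, on both the Hölder scale and the $L^2$ Sobolev scale. Above it, the frequency-$\lambda$ part of the force can be resolved in $O(\lambda^{1/2})$ steps on average, and the resulting impulses are summable. Below it, curved valleys of arbitrarily small Hölder norm can deflect almost an entire beam by a fixed amount.

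The endpoint 3/4 is not decided here. Nor do we know whether the potential of Theorem 2.3(b) admits individual solutions for almost every initial value once the bound on concentration of volume is dropped. It would also be of interest to determine whether semiclassical limits of the Schrödinger equation with a potential in $C^\alpha$, $\alpha>3/4$, are carried by generalised flows.

## References

1. L. Ambrosio, Transport equation and Cauchy problem for BV vector fields, *Invent. Math.* 158 (2004).
2. V. I. Arnold, V. V. Kozlov and A. I. Neishtadt, *Mathematical Aspects of Classical and Celestial Mechanics*, 3rd ed., Springer, 2006.
3. R. F. Bass and Z.-Q. Chen, Stochastic differential equations for Dirichlet processes, *Probab. Theory Related Fields* 121 (2001).
4. F. Berthelin and S. Junca, Averaging lemmas with a force term in the transport equation, arXiv:0811.4553.
5. F. Bouchut, Renormalized solutions to the Vlasov equation with coefficients of bounded variation, *Arch. Ration. Mech. Anal.* 157 (2001). See also [16].
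6. Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, *J. Amer. Math. Soc.* 2 (1989).
7. E. Candès, L. Demanet and L. Ying, A fast butterfly algorithm for the computation of Fourier integral operators, *Multiscale Model. Simul.* 7 (2009).
8. T. Cass, C. Litterer and T. Lyons, Integrability and tail estimates for Gaussian rough differential equations, *Ann. Probab.* 41 (2013).
9. R. Catellier and M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, *Stochastic Process. Appl.* 126 (2016).
10. N. Champagnat and P.-E. Jabin, Well-posedness in any dimension for Hamiltonian flows with non BV force terms, *Comm. Partial Differential Equations* 35 (2010).
11. M. Colombo, E. Hess-Childs and K. Rowan, Effective Lagrangian regularity and the uniqueness threshold for random Hölder velocity fields, arXiv:2608.05931.
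12. R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).
13. R. J. DiPerna and P.-L. Lions, Global weak solutions of Vlasov–Maxwell systems, *Comm. Pure Appl. Math.* 42 (1989).
14. F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988).
15. D. Han-Kwan, $L^1$ averaging lemma for transport equations with Lipschitz force fields, arXiv:1011.6032.
16. M. Hauray, On Liouville transport equation with a force field in $BV_{\rm loc}$, arXiv:1310.0976.
17. P.-E. Jabin and N. Masmoudi, DiPerna–Lions flow for relativistic particles in an electromagnetic field, *Arch. Ration. Mech. Anal.* 217 (2015).
18. W. Rudin, Some theorems on Fourier coefficients, *Proc. Amer. Math. Soc.* 10 (1959).
19. E. N. Tsyganov, Some aspects of the mechanism of a charge particle penetration through a monocrystal, Fermilab report TM-682, 1976.
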